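\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Boundary Harnack inequalities for Kolmogorov equations\\ with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the boundary Harnack inequality for kinetic Kolmogorov equations in divergence form with bounded measurable coefficients, both at the grazing set of an absorbing wall and in every intrinsic Lipschitz domain. At the grazing set we also obtain the backward Harnack inequality and the H\"older continuity of quotients of solutions. In Lipschitz domains these two further properties hold under a one-sided smallness condition on the boundary. Without it they can fail, even for constant coefficients.
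\end{abstract}

\section{Introduction}

We study the boundary behaviour of solutions to the Kolmogorov equation
\begin{equation}\label{PDE}
Lu:=Yu-\operatorname{div}_v(A\nabla_vu)-b\cdot\nabla_vu=0,\qquad Y:=\partial_t+v\cdot\nabla_x,
\end{equation}
in an open set $\Omega$ of points $z=(t,x,v)\in\R\times\R^d\times\R^d$. We write $x=(x',x_d)$ and $v=(v',v_d)$. The translations, dilations and gauges adapted to \eqref{PDE} are
\[
z_0\circ z=(t_0+t,\,x_0+x+tv_0,\,v_0+v),\qquad \delta_rz=(r^2t,r^3x,rv),
\]
\[
\|z\|=\max\{|t|^{1/2},|x|^{1/3},|v|\},\qquad \|z\|'=\max\{|t|^{1/2},|x|^{1/3},|v'|\}.
\]
Note that $\|z_0\circ z\|\le\|z_0\|+\|z\|$. Two hypotheses are in force throughout.

\begin{assumption}\label{assA}
The symmetric matrix $A$ and the vector $b$ are measurable functions of $z$, with $\Lambda^{-1}I\le A\le\Lambda I$ and $|b|\le\Lambda$.
\end{assumption}

\begin{assumption}\label{assB}
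The domain $\Omega$, its absorbing boundary $\Gamma$ and its set of base points $\Sigma$ are of one of the following types.
\begin{itemize}
\item[\rm(W)] A wall: $\Omega=\{x_d>0\}$, $\Gamma=\{x_d=0,\ v_d\ge0\}$, and $\Sigma=\{x_d=v_d=0\}$ is the grazing set. In this case we put $M=1$.
\item[\rm(G)] An intrinsic Lipschitz graph: $\Omega=\{v_d>\psi(t,x,v')\}$ and $\Gamma=\Sigma=\partial\Omega$. For some $M\ge1$, any two points $z_0,z_1$ of the graph of $\psi$ satisfy
\begin{equation}\label{lip}
|v_{1,d}-v_{0,d}|\le M\|z_0^{-1}\circ z_1\|'.
\end{equation}
\end{itemize}
\end{assumption}

Case (W) describes a Langevin particle that is removed when it hits the wall of a container. In case (G) the constraint acts on the diffusing variable. This happens in finance, for barriers and exercise regions of Asian options.

A boundary Harnack inequality says that positive solutions which vanish on a portion of the boundary do so at the same rate. For measurable coefficients it is due to Caffarelli, Fabes, Mortola and Salsa \cite{CFMS} in the elliptic case. The parabolic theory, including the backward Harnack inequality and the H\"older continuity of quotients, was developed in \cite{FGS} and \cite{FSY}. For equation \eqref{PDE}, local boundedness goes back to Pascucci and Polidoro \cite{PP}, and the interior Harnack inequality to Golse, Imbert, Mouhot and Vasseur \cite{GIMV}.

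At a wall, H\"older continuity of solutions was proved by Hwang, Jang and Vel\'azquez \cite{HJV} for the model equation, and by Silvestre \cite{Si} and Zhu \cite{Zh} for measurable coefficients. Kim and Weidner \cite{KW} recently obtained boundary Harnack estimates of optimal order near the grazing set, for regular coefficients. To our knowledge, for measurable coefficients not even the boundedness of the quotient was known.

For Lipschitz graphs, a Carleson estimate was proved by Cinti, Nystr\"om and Polidoro \cite{CNP}. Nystr\"om and Polidoro \cite{NP} established the backward Harnack inequality and the H\"older continuity of quotients for $A=I$, \emph{assuming that $\psi$ does not depend on $x_d$}. Litsg{\aa}rd and Nystr\"om \cite{LN} allowed measurable $A$, with both $A$ and $\psi$ independent of $x_d$. Nystr\"om \cite{Ny} has recently treated asymptotically cylindrical domains. As far as we know, whether the theory of \cite{NP} extends to all intrinsic Lipschitz domains has remained open.

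We settle both questions. The statements use the following conventions.

\begin{notation}
We set $B_r(z_0)=\{z_0\circ z:\|z\|<r\}$ and $\Omega_r(z_0)=\Omega\cap B_r(z_0)$. Let $e=-e_d$ in case {\rm(W)} and $e=e_d$ in case {\rm(G)}. For $z_0\in\Sigma$ we define the reference point
\[
P_r(z_0)=z_0\circ\delta_r\big(-a^3,\,-\tfrac12a^3e,\,\tfrac12e\big)\in\Omega_r(z_0),\qquad a:=\frac1{20M}.
\]
We omit $z_0$ when $z_0=0$. A function on $\Omega_r(z_0)$ \emph{vanishes on $\Gamma$} if it tends to zero at every point of $\Gamma\cap B_r(z_0)$. Unless otherwise stated, constants are positive and depend only on $d,\Lambda,M$.
\end{notation}

\begin{theorem}[Boundary Harnack inequality]\label{t1}
There is a constant $C$ with the following property. Let $z_0\in\Sigma$, $0<r\le1$, and let $u,w$ solve \eqref{PDE} in $\Omega_r(z_0)$. If $w\ge0$, and $u$ is bounded and vanishes on $\Gamma$, then
\begin{equation}\label{bhp}
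w(P_r(z_0))\,|u(z)|\le C\Big(\sup_{\Omega_r(z_0)}|u|\Big)\,w(z),\qquad z\in\Omega_{r/C}(z_0).
\end{equation}
\end{theorem}

\begin{theorem}[Backward Harnack inequality and H\"older estimate]\label{t2}
There are constants $\eps_0,\alpha,C$ with the following property. In the setting of Theorem \ref{t1}, suppose that $w$ is also bounded and vanishes on $\Gamma$, and that $w(P_r(z_0))>0$. In case {\rm(G)} suppose moreover that
\begin{equation}\label{small}
\psi(t,x-se_d,v')\le\psi(t,x,v')+\eps_0s^{1/3}\qquad\text{for all }(t,x,v')\text{ and }0<s\le r^3.
\end{equation}
Put $H=\sup_{\Omega_r(z_0)}w/w(P_r(z_0))$. Then, for $0<\varrho\le r/C$, we have $w>0$ in $\Omega_\varrho(z_0)$ and
\begin{align}
\sup_{\Omega_\varrho(z_0)}w&\le C\Big(1+H\Big(\frac\varrho r\Big)^\alpha\Big)\,w(P_\varrho(z_0)),\label{back}\\
\osc_{\Omega_\varrho(z_0)}\frac uw&\le CH\Big(\frac\varrho r\Big)^\alpha\,\frac{\sup_{\Omega_r(z_0)}|u|}{w(P_r(z_0))}.\label{hold}
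\end{align}
\end{theorem}

Condition \eqref{small} places no restriction on $M$ or on the way $A$ depends on $x_d$, and it requires no improvement at small scales. It holds if $\psi$ is non-decreasing in $x_d$. It also holds for small $r$ if the modulus of continuity of $\psi$ in $x_d$ is $o(s^{1/3})$. The next result shows that it cannot be dropped.

\begin{theorem}\label{t3}
Let $A=I$ and $b=0$. There are $\mu>0$ and $\lambda\in(\frac12,1)$ such that $\Omega=\{v_d>-\mu(x_d)_+^{1/3}\}$ is of type {\rm(G)} and the following holds. There are bounded, smooth, positive solutions $u,w$ in $\Omega_1$, vanishing on $\Gamma$, such that $u/w$ has no limit at the origin and
\[
w(P_\varrho)=\frac\varrho2,\qquad \sup_{\Omega_\varrho}w\ge c\varrho^\lambda,\qquad 0<\varrho\le1.
\]
In particular both \eqref{back} and \eqref{hold} fail.
\end{theorem}

\begin{remark}\label{rinv}
If $u$ solves \eqref{PDE} and $r\le1$, then $z\mapsto u(z_0\circ\delta_rz)$ solves an equation of the same form with the same $\Lambda$. If $z_0\in\Sigma$, the transformed domain has the same type and the same $M$, and \eqref{small} becomes the same condition with $r=1$. We may therefore normalize $z_0=0$ and $r=1$. When $b=0$, every $r>0$ is allowed.
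\end{remark}

\begin{remark}\label{rwall}
Curved walls of class $C^{1,1}$ reduce to case {\rm(W)} by the change of variables in Appendix \ref{app}. By \cite{Si,Zh}, energy solutions with zero inflow trace are continuous up to the wall, so they vanish on $\Gamma$ in our sense.
\end{remark}

The main difficulty in Theorem \ref{t1} is the region $x_d\ll v_d^3$ next to a wall. There solutions are as small as $\exp(-cv_d^3/x_d)$. With measurable coefficients, the upper and lower bounds of this form have different constants $c$, so their ratio gives no information.

We handle this region with the method that Lanconelli and Pascucci \cite{LP}, following Aronson \cite{Ar}, used to bound the fundamental solution. An energy estimate with an exponential weight is made pointwise by Moser's estimate, and the invariance of the class of operators carries it to all scales. We apply this to the negative part of $w-\eps u$, with $x_d^{2/3}$ playing the role of time in the weight (Theorem \ref{gauss}). It follows that a point where $w-\eps u<0$ produces another one nearby at which $v_d^3/x_d$ is much smaller. After finitely many steps we reach the region $v_d^3\le x_d$, where an iteration due to De Silva and Savin \cite{DS} gives positivity.

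Section \ref{s2} contains the local estimates. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5} respectively. Some of the constants, including $\eps_0$, come from compactness arguments and are not explicit.

\section{Moser's estimate and Harnack chains}\label{s2}

This section is devoted to a lower bound for non-negative solutions away from $\Gamma$, Theorem \ref{lower} below. We first fix the notion of solution and state the interior results that we use.

\begin{definition}
Let $u\in L^\infty_{\rm loc}$ and $\nabla_vu\in L^2_{\rm loc}$ in an open set. We call $u$ a \emph{solution} if $Lu=0$ in the sense of distributions. We call it a \emph{sub-solution} if $L(F(u))\le0$ for every convex non-decreasing $F\in C^2(\R)$.
\end{definition}

A solution has $Yu\in L^2_{t,x}H^{-1}_v$ locally, so the usual chain rule applies. In particular $(u-\eta)_+\Theta^2$ is an admissible test function for $\Theta\in C_0^\infty$. Moreover, $\chi\,(u-\eta)_+$ is a sub-solution whenever $\chi=\chi(t,x)\ge0$ is smooth and $Y\chi\le0$ on $\{u>\eta\}$.

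\begin{theorem}[\cite{GIMV,GM}]\label{known}
{\rm(i)} If $g\ge0$ is a sub-solution in $B_r(z_0)$ and $0<\varrho<r\le1$, then
\[
\sup_{B_\varrho(z_0)}g\le C(r-\varrho)^{-2d-1}\|g\|_{L^2(B_r(z_0))}.
\]
{\rm(ii)} Solutions are continuous. There are constants $\theta,\Delta\in(0,1)$ and $C$ such that every solution $w\ge0$ in $B_1$ satisfies $w(-\Delta,x,v)\le Cw(0)$ for $|x|<\theta^3$ and $|v|<\theta$.
\end{theorem}

We measure the distance from $z\in\Omega$ to $\Gamma$ by
\[
D(z)=\max\{x_d^{1/3},-v_d\}\quad\text{in case (W)},\qquad D(z)=v_d-\psi(t,x,v')\quad\text{in case (G)}.
\]
Under the changes of variables in Remark \ref{rinv}, $D$ scales like $r$. We have
\begin{equation}\label{Dprop}
D(P_r(z_0))\ge r/4,\qquad |\Omega_1\cap\{D<\delta\}|\le C\delta .
\end{equation}
From now on $\kappa:=a^2/4$.

\begin{theorem}\label{lower}
For every $\delta>0$ there is $c(\delta)\in(0,1)$ such that, if $0\in\Sigma$ and $w\ge0$ is a solution in $\Omega_1$, then
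\[
w\ge c(\delta)\,w(P_1)\qquad\text{in }\Omega_{2\kappa}\cap\{D\ge\delta\}.
\]
\end{theorem}

We need three lemmas, all of which are used again later. A \emph{flight} is a segment $\{(t+s,x+sv,v):0\le s\le T\}$ with $T>0$. A \emph{polygon} is a finite sequence of flights, each starting at the time and position where the previous one ends; the velocity may jump. We identify a set $E$ of pairs $(t,x)$ with $E\times\R^d$. If $E$ is open, we call it a \emph{past set} for an open set $O$ when every flight in $O$ that ends in $E$ also starts in $E$. The whole space is always a past set.

\begin{lemma}[Moser's estimate up to the boundary]\label{moser}
Let $B=B_r(z_1)$, with arbitrary centre and $r\le1$, and let $E$ be a past set for $\Omega\cap B$. Let $u$ be a solution in $\Omega\cap B$ with $\limsup u\le0$ at every point of $\Gamma\cap B$. Then
\[
\sup_{\Omega\cap E\cap B_{r/2}(z_1)}u_+\le Cr^{-2d-1}\|u_+\|_{L^2(\Omega\cap E\cap B)}.
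\]
\end{lemma}

\begin{proof}
As in \cite{Si}, we extend by zero. Fix $\eta>0$, put $B'=B_{3r/4}(z_1)$, and let $F$ be the closure of $\{u>\eta\}\cap B'$. It is a compact subset of $B$ which does not meet $\Gamma$.

In case (G) let $\chi_1=1$. In case (W) let $\chi_1(x_d)$ be smooth and non-decreasing, equal to $0$ for $x_d\le\tau$ and to $1$ for $x_d\ge2\tau$. For small $\tau$ we have $v_d<0$ on $F\cap\{x_d\le2\tau\}$, so $Y\chi_1\le0$ on $F$. In both cases $F\cap\operatorname{supp}\chi_1$ is a compact subset of $\Omega\cap B$.

Let $\chi_2$ be a mollification of $\mathbf 1_E$ in the variables $(t,x)$. Since $\mathbf 1_E$ does not increase along flights in $\Omega\cap B$, we have $Y\chi_2\le0$ on that compact set if the mollifier has small support. Hence $\chi_1\chi_2(u-\eta)_+$, extended by zero, is a sub-solution in $B'$. We apply Theorem \ref{known}(i), remove the mollification, and then let $\tau\to0$ and $\eta\to0$.
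\end{proof}

The next two lemmas are versions of the standard Harnack chain construction; compare \cite{AEP}.

\begin{lemma}\label{chain}
Let $r\le1$, $t_1-t_0\ge r^2$, and let $X\in C^{1,1}([t_0,t_1];\R^d)$ satisfy $|\ddot X|\le1/r$. Put $Z(t)=(t,X(t),\dot X(t))$. If $w\ge0$ is a solution in $\bigcup_tB_r(Z(t))$, then
\[
w(Z(t_0))\le\exp\big(C(t_1-t_0)/r^2\big)\,w(Z(t_1)).
\]
\end{lemma}

\begin{proof}
Divide $[t_0,t_1]$ into $\lceil(t_1-t_0)/(\Delta\theta^6r^2)\rceil$ equal steps. Their length is $\Delta\varrho^2$ with $\varrho\le\theta^3r$. By Taylor's formula, $Z(t-\Delta\varrho^2)=Z(t)\circ(-\Delta\varrho^2,x,v)$ with $|v|<\varrho^2/r\le\theta\varrho$ and $|x|<\varrho^4/r\le\theta^3\varrho^3$. At each step we apply Theorem \ref{known}(ii) in $B_\varrho(Z(t))$.
\end{proof}

Suppose that $0\in\Sigma$, and consider the box
\[
\cR=\{\|z\|'<5a,\ |v_d|<3/4\}\subset B_1.
\]
In case (G), \eqref{lip} gives $|\psi|<1/4$ on $\cR$. Therefore, in both cases, the sections $\{v:(t,x,v)\in\Omega\cap\cR\}$ are connected. For $z,\hat z\in\Omega\cap\cR$ we write $z\prec\hat z$ if a polygon contained in $\Omega\cap\cR$ leads from $(t,x)$ to $(\hat t,\hat x)$.

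For domains of type (G) with the same $M$ and with the origin on the boundary, $\Omega^j\to\Omega$ means that $\psi_j\to\psi$ locally uniformly. By \eqref{lip} and the Arzel\`a--Ascoli theorem, every such sequence has a subsequence converging to a domain of the same class. In case (W) the sequence of domains is constant.

\begin{lemma}\label{prop}
Let $\Omega^j\to\Omega$, and let $w_j\ge0$ solve $L_jw_j=0$ in $\Omega^j_1$, where each $L_j$ satisfies Assumption \ref{assA}. If $z\prec\hat z$ in $\Omega$, $z_j\to z$ and $\hat z_j\to\hat z$, then there is $N$, independent of $j$, such that $w_j(z_j)\le Nw_j(\hat z_j)$ for large $j$.
\end{lemma}

\begin{proof}
At each vertex of the polygon, join the two velocities by a Lipschitz path in the corresponding section of $\Omega\cap\cR$. Do the same at the two ends, using $v$ and $\hat v$. These paths and the flights form a compact subset of $\Omega\cap\cR$.

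Modify the velocity of the polygon so that it runs through each path in a time $\eta$. The position changes by $O(\eta)$, and adding a cubic polynomial of size $O(\eta)$ restores the final point. For small $\eta$ we obtain a curve $(t,X,\dot X)$ from $z$ to $\hat z$ in $\Omega\cap\cR$, with $X\in C^{1,1}$. Extending $X$ affinely and adding cubics that tend to zero, we obtain curves from $z_j$ to $\hat z_j$. For large $j$ they have bounded acceleration and lie in a fixed compact subset of $\Omega\cap\cR$. So Lemma \ref{chain} applies to them with a fixed small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We first prove the bound in the larger set $\Omega_{3\kappa}$, at points where $D\ge\delta$ in case (G) and where $x_d\ge\delta$ in case (W). If it fails, there are $\Omega^j\to\Omega$, solutions $w_j\ge0$ and points $z_j\to z\in\Omega\cap\overline{B_{3\kappa}}$ with $w_j(z_j)<w_j(P_1)/j$. The flight from the time and position of $P_1$ to those of $z$ has velocity
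\[
V=\frac{x+\frac12a^3e}{t+a^3},\qquad |V-\tfrac12e|\le a.
\]
It lies in $\Omega\cap\cR$, by convexity in case (W) and because $V_d>1/4$ in case (G). Thus $P_1\prec z$, which contradicts Lemma \ref{prop}.

It remains to consider, in case (W), a point $z\in\Omega_{2\kappa}$ with $v_d\le-\delta$. We may assume that $\delta\le\kappa$. Then $B_\delta(z)$ is contained in $B_{3\kappa}$ and does not meet $\Gamma$. By the first part, for each $\tau>0$ we have $w\ge m:=c'(\tau)w(P_1)$ in $\Omega_{3\kappa}\cap\{x_d\ge\tau\}$. Lemma \ref{moser}, applied to $m-w$ in $B_\delta(z)$, gives
\[
m-w(z)\le C\delta^{-2d-1}\tau^{1/2}m.
\]
If $\tau$ is small in terms of $\delta$, then $w(z)\ge m/2$.
\end{proof}

For the rest of the paper we define $c_1$ and $\gamma>0$ by
\begin{equation}\label{c1}
c_1=\tfrac12\,c(\kappa^2/4)=\kappa^\gamma .
\end{equation}

\section{Gaussian upper bound and comparison of solutions}\label{s3}

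Here we prove Theorem \ref{t1}. We start with the Gaussian bound. A trajectory confined to $\{v_d^3>Kx_d\}$ crosses the layer $\{0<x_d<2y\}$ in a time of order at most $y^{2/3}K^{-1/3}$. This time is the variance in the estimate.

\begin{theorem}[Gaussian upper bound]\label{gauss}
Assume {\rm(W)}, and let $z_0\in\Sigma$, $0<\ell\le1$ and $y,K>0$. Let $g\le1$ be a solution in $\Omega_\ell(z_0)$ such that $\limsup g\le0$ on $\Gamma\cap B_\ell(z_0)$ and
\[
g\le0\qquad\text{in }\Omega_\ell(z_0)\cap\{x_d<2y,\ v_d^3\le Kx_d\}.
\]
Then, with $T=y^{2/3}K^{-1/3}$,
\begin{equation}\label{gb}
\int_{\Omega_{\ell/2}(z_0)\cap\{x_d<3y/2\}}g_+^2\le C\exp\Big(-\frac{\ell^2}{CT}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Dilations preserve $K$ and $\ell^2/T$, so we may take $z_0=0$ and $\ell=1$. Fix $\phi\in C_0^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$. Let $\chi(x_d)$ be smooth and non-increasing, equal to $1$ for $x_d\le3y/2$ and to $0$ for $x_d\ge2y$. For $\mu\ge1$ and $\lambda>0$ put
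\[
\omega=e^{\mu\phi}-1,\qquad \vartheta=\chi(x_d)\exp\big(-\lambda(x_d/y)^{2/3}\big),\qquad \Theta=\omega\vartheta,
\]
and let $f=(g-\eta)_+$ with $\eta>0$.

Where $f\vartheta\ne0$ we have $v_d>(Kx_d)^{1/3}>0$. By the boundary condition, $f\Theta$ therefore has compact support in $\Omega_1$. At the same points
\[
Y\vartheta\le-\frac{2\lambda}{3}\,y^{-2/3}x_d^{-1/3}v_d\,\vartheta\le-\frac{2\lambda}{3T}\,\vartheta .
\]
Testing the equation with $f\Theta^2$ gives
\[
-\int f^2\Theta\,Y\Theta+\int\Theta^2A\nabla_vf\cdot\nabla_vf=-2\int f\Theta\,A\nabla_vf\cdot\nabla_v\Theta+\int f\Theta^2\,b\cdot\nabla_vf .
\]
By Young's inequality, $-\int f^2\Theta\,Y\Theta\le C\int f^2(|\nabla_v\Theta|^2+\Theta^2)$. Since $\nabla_v\vartheta=0$ and $|Y\omega|+|\nabla_v\omega|\le C\mu(\omega+1)$, we obtain
\[
\frac{2\lambda}{3T}\int_{\Omega_1}f^2\vartheta^2\omega^2\le C_0\mu^2\int_{\Omega_1}f^2\vartheta^2(\omega^2+1).
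\]
The choice $\lambda=3C_0\mu^2T$ yields $\int f^2\vartheta^2\omega^2\le\int f^2\vartheta^2\le|B_1|$.

On the domain of integration in \eqref{gb} we have $\vartheta^2\omega^2\ge\frac14e^{2\mu-4\lambda}$. We take $\mu=1/(12C_0T)$, so that $4\lambda=\mu$, and let $\eta\to0$. This proves \eqref{gb} when $12C_0T\le1$. Otherwise \eqref{gb} follows from $g\le1$.
\end{proof}

The second ingredient is the iteration step of De Silva and Savin \cite{DS}, adapted to our geometry.

\begin{lemma}\label{iter}
There is a constant $\eps_1\in(0,1)$ with the following property. Let $z_0\in\Sigma$, $r\le1$, $m>0$, and let $h$ be a solution in $\Omega_r(z_0)$ with $\liminf h\ge0$ on $\Gamma\cap B_r(z_0)$. Suppose that
\begin{equation}\label{hyp}
h(P_r(z_0))\ge m,\qquad h\ge-\eps_1m\quad\text{in }\Omega_r(z_0).
\end{equation}
Then $h\ge c_1m$ in $\Omega_{2\kappa r}(z_0)\cap\{D\ge\kappa^2r/4\}$, and \eqref{hyp} holds with $(\kappa r,c_1m)$ in place of $(r,m)$.
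\end{lemma}

\begin{proof}
Normalize $z_0=0$ and $r=m=1$. Let $\eps_1=\min\{c_1,c(\delta)\}$, with $\delta$ to be chosen. We apply Theorem \ref{lower} to $h+\eps_1$ twice. First, $h\ge2c_1-\eps_1\ge c_1$ in $\Omega_{2\kappa}\cap\{D\ge\kappa^2/4\}$, and this set contains $P_\kappa$. Second, $h\ge0$ in $\Omega_{2\kappa}\cap\{D\ge\delta\}$. By Lemma \ref{moser} and \eqref{Dprop}, it follows that $-h\le C\delta^{1/2}\eps_1$ in $\Omega_\kappa$. We choose $\delta$ so that $C\delta^{1/2}\le c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We may assume that $z_0=0$, $r=1$, $\sup_{\Omega_1}|u|=1$ and $w(P_1)=1$. Since $u$ can be replaced by $-u$, it suffices to show that
\[
h:=w-\eps_1c_1u\ge0\qquad\text{in }\Omega_{1/C}.
\]

\noindent{\bf Step 1.} Let $\kappa_1=\kappa^2/(2M)$. We show that
\begin{equation}\label{nt}
h(z)\ge D(z)^\gamma\qquad\text{for }z\in\Omega_{\kappa_1},\text{ provided that }v_d^3\le x_d\text{ in case (W)}.
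\end{equation}
Define the projection $\bar z\in\Sigma$ of $z$ by $\bar z=(t,x,v',\psi(t,x,v'))$ in case (G), and by $\bar z=(t,x',0,v',0)$ in case (W). For $z$ as in \eqref{nt} we have $\|\bar z\|<\kappa$ and $\|\bar z^{-1}\circ z\|=D(z)\le\kappa^2$.

By Theorem \ref{lower} and \eqref{Dprop}, $w(P_\kappa(\bar z))\ge2c_1$. Hence $h$ satisfies \eqref{hyp} at $\bar z$ with $(r,m)=(\kappa,c_1)$. By Lemma \ref{iter} it does so with $(\kappa^k,c_1^k)$ for every $k\ge1$. Choose $k$ with $\kappa^{k+2}<D(z)\le\kappa^{k+1}$. The first conclusion of the lemma gives $h(z)\ge c_1^{k+1}\ge D(z)^\gamma$.

This proves the theorem in case (G). From now on we assume (W).

\medskip\noindent{\bf Step 2.} We claim that there is a constant $s_0\le1/16$ with the following property. Let $z\in\Omega$ satisfy $h(z)<0$, and write
\[
y=x_d,\qquad s=v_d,\qquad K=s^3/y.
\]
If $K>1$, $s\le s_0$ and $B_{\sqrt s}(\bar z)\subset B_{\kappa_1}$, then $h$ is negative at some point of
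\begin{equation}\label{next}
\Omega_{\sqrt s}(\bar z)\cap\{x_d<2y,\ v_d^3\le Kx_d/16\}.
\end{equation}

Suppose that $h\ge0$ in this set. We use coordinates centred at $\bar z$, in which $z=(0,ye_d,se_d)$, and we put $N=K/s$. Theorem \ref{gauss} applies to $g=-h$, with $\ell=\sqrt s$ and with $K/16$ in place of $K$. Here $T=16^{1/3}s^2/K$, so
\begin{equation}\label{L2}
\|h_-\|_{L^2(U)}\le Ce^{-cN},\qquad U:=\Omega_{\sqrt s/2}\cap\{x_d<3y/2\}.
\end{equation}
Consider the curve $Z=(t,X,\dot X)$ given by
\[
X(t)=\Big(y+st+\frac{s^2t^2}{2y}\Big)e_d,\qquad -\frac ys\le t\le0.
\]
It starts at a point $z^*$ with $x_d=y/2$ and $v_d=0$, and it ends at $z$. With $\varrho=1/(8N)$ we have
\[
|\ddot X|=N\le1/\varrho,\qquad y/s=64K\varrho^2,\qquad \|Z(t)\|\le s.
\]
On $B_{2\varrho}(Z(t))$ the coordinate $x_d$ differs from $X_d(t)\in[y/2,y]$ by at most $8\varrho^3+4\varrho^2s<y/4$. Also $s+2\varrho\le2s\le\sqrt s/2$. Hence $B_{2\varrho}(Z(t))\subset U$. By \eqref{L2} and Theorem \ref{known}(i),
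\[
h\ge-\eta\quad\text{in }\bigcup_tB_\varrho(Z(t)),\qquad \eta:=CN^{2d+1}e^{-cN}.
\]
Now we apply Lemma \ref{chain} to $h+\eta$. Using \eqref{nt} at $z^*$ and the inequality $y\ge N^{-3}$, we find
\[
cN^{-\gamma}\le h(z^*)\le e^{CK}\big(h(z)+\eta\big)\le CN^{2d+1}e^{(Cs-c)N}.
\]
Since $N\ge1/s$, this is impossible when $s_0$ is small. The claim follows.

\medskip\noindent{\bf Step 3.} Choose $\kappa_2\le s_0$ with $\kappa_2+4\sqrt{\kappa_2}\le\kappa_1$, and suppose that $h(z^0)<0$ for some $z^0\in\Omega_{\kappa_2}$. We construct points $z^j\in\Omega_{\kappa_1}$ with $h(z^j)<0$, and denote their parameters from Step 2 by $y^{(j)},s^{(j)},K^{(j)}$. By \eqref{nt}, every such point has $K^{(j)}>1$.

Given $z^j$, Step 2 provides $z^{j+1}$ in the set \eqref{next}. Since $\|\bar z^j\|\le\|z^j\|$, we get
\[
K^{(j+1)}\le K^{(j)}/16,\qquad s^{(j+1)}\le s^{(j)}/2,\qquad \|z^{j+1}\|\le\|z^j\|+\sqrt{s^{(j)}}.
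\]
The numbers $\sqrt{s^{(j)}}$ add up to at most $4\sqrt{\kappa_2}$. So all the balls involved stay in $B_{\kappa_1}$, and the construction never stops. But then $1<K^{(j)}\le16^{-j}K^{(0)}$ for every $j$, a contradiction.
\end{proof}

\section{Backward Harnack inequality}\label{s4}

In this section $0\in\Sigma$ and $S(\varrho)=\sup_{\Omega_\varrho}w$. Following Fabes, Safonov and Yuan \cite{FSY}, we first prove the backward inequality at scales where $S$ grows at most polynomially. The idea is that, among the points which can influence a small ball $B_\sigma$, all but a set of small measure can also influence $P_\sigma$.

\begin{lemma}\label{key}
For every $q>0$ there are an integer $n\ge1$ and constants $\eps_0,C$, depending also on $q$, such that the following holds with $\sigma=\kappa^n$. In case {\rm(G)} assume \eqref{small} with $r=1$. If $w\ge0$ is a bounded solution in $\Omega_1$ which vanishes on $\Gamma$, and $S(\sigma)\ge\sigma^qS(1)$, then $S(\sigma)\le Cw(P_\sigma)$.
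\end{lemma}

\begin{proof}
Fix an integer $N>2q$ and let $\sigma=\kappa^n\le2^{-N}a$. Suppose that no $\eps_0$ and $C$ work for this $\sigma$. We shall deduce that
\begin{equation}\label{absurd}
\sigma^q\le C_N\sigma^{N/2},
\end{equation}
with $C_N$ independent of $\sigma$. This is false for large $n$, which proves the lemma.

By assumption there are domains $\Omega^j\to\Omega$, operators $L_j$ and solutions $w_j$ with
\[
S_j(1)=1,\qquad S_j(\sigma)\ge\sigma^q,\qquad w_j(P_\sigma)\to0.
\]
In case (G), $\psi_j$ satisfies \eqref{small} with $\eps_0=1/j$, so the limit $\psi$ is non-decreasing in $x_d$. By Lemma \ref{prop},
\begin{equation}\label{zero}
w_j(z)\to0\qquad\text{whenever }z\prec P_\sigma\text{ in }\Omega.
\end{equation}

\medskip\noindent{\bf Step 1.} We construct a past set. Let $\Omega'=\Omega$ in case (W), and $\Omega'=\{v_d>\psi-\sigma\}$ in case (G). Let $E$ consist of $E_0=\{|t|<\sigma^2,\ |x|<\sigma^3\}$ together with all $(t,x)$ from which a polygon in $\Omega'\cap B_a$ leads to $E_0$. Small translations in $(t,x)$ of such a polygon have the same property, so $E$ is open. For large $j$ we have $\Omega^j_a\subset\Omega'$, and then $E$ is a past set for $\Omega^j_a$.

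Speeds in $B_a$ are less than $a$, so the points of $E$ satisfy $t<\sigma^2$ and $|x|\le\sigma^3+a(\sigma^2-t)$. Let $(t_P,x_P)$ be the time and position of $P_\sigma$. Since $\sigma\le a/2$, we obtain
\begin{equation}\label{cone}
|x|+|x_P|\le2a|t|,\qquad \Big|\frac{x_P-x}{t_P-t}\Big|\le4a,\qquad\text{for }(t,x)\in E,\ t\le-2\sigma^2.
\end{equation}

\medskip\noindent{\bf Step 2.} We show that $z\prec P_\sigma$ for all $z\in\Omega_a\cap E$ outside a set of measure at most $C\sigma$. We first discard the points with $-4\sigma^2<t<\sigma^2$. In case (W) nothing more is needed: by \eqref{cone}, the flight from $(t,x)$ to $(t_P,x_P)$ lies in $\Omega\cap\cR$.

In case (G) let $\Xi(t,x')=\sup\{x_d:(t,x)\in E\}$. We also discard the points with $\Xi-\sigma\le x_d\le\Xi$. For each remaining $z$ there is $\beta\ge\sigma$ with $(t,x+\beta e_d)\in E$, and $\beta\le4a|t|$ by \eqref{cone}. Let $X(\cdot)$ be the position along a polygon in $\Omega'\cap B_a$ from $(t,x+\beta e_d)$ to $E_0$. Put
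\[
t_*=-2\sigma^2,\qquad \beta_*=\frac{t_P-t_*}2\in(0,\sigma^2),\qquad p=\frac{\beta-\beta_*}{t_*-t}.
\]
Since $|t|/2\le t_*-t\le a^2$, we have $\sigma\le p\le8a$. Define
\[
\widetilde X(s)=X(s)-\big(\beta-p(s-t)\big)e_d,\qquad t\le s\le t_*.
\]
This polygon starts at $(t,x)$, has velocity $\dot X+pe_d$, and lies in $\cR$. It also lies in $\Omega$, because $\widetilde X_d\le X_d$ and the monotonicity of $\psi$ give
\[
\psi(s,\widetilde X,\dot X')\le\psi(s,X,\dot X')<\dot X_d+\sigma\le\dot X_d+p.
\]
We complete it by the flight from $(t_*,\widetilde X(t_*))$ to $(t_P,x_P)$, whose velocity is
\[
V=\frac12e_d+\frac{x_P-X(t_*)}{t_P-t_*}.
\]
Since $(t_*,X(t_*))\in E$, \eqref{cone} gives $|V-\frac12e_d|\le4a\le\frac15$. So this flight lies in $\Omega\cap\cR$ too, and $z\prec P_\sigma$.

\medskip\noindent{\bf Step 3.} Fix $\eta>0$. By Step 2, \eqref{zero} and dominated convergence, for large $j$ we have
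\[
|\{w_j>\eta\}\cap\Omega^j_a\cap E|\le C\sigma.
\]
We apply Lemma \ref{moser} to $w_j-\eta$, with the past set $E$, in the balls $B_{2^{-i}a}$ for $0\le i<N$. Each application gains a factor $C_N\sigma^{1/2}$ in the supremum. Thus, with a new $C_N$, we have $w_j\le\eta+C_N\sigma^{N/2}$ in $\Omega^j\cap E\cap B_{2^{-N}a}$. This set contains $\Omega^j_\sigma$, and \eqref{absurd} follows on letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Normalize $z_0=0$ and $r=1$. By Theorem \ref{lower}, $w>0$ in $\Omega_{2\kappa}$. We take $n$ and $\eps_0$ from Lemma \ref{key} with $q=2\gamma$.

\medskip\noindent{\bf Step 1.} We prove \eqref{back}. By Theorem \ref{lower}, \eqref{Dprop} and \eqref{c1},
\begin{equation}\label{forw}
w(P_\varrho)\ge c_1w(P_{\kappa^k}),\qquad \kappa^{k+2}\le\varrho\le\kappa^{k+1},\ k\ge0.
\end{equation}
Fix $k\ge0$, and let $j\in\{0,\dots,k\}$ maximize $c_1^{-2j}S(\kappa^j)$. If $j\ge n$, then $S(\kappa^j)\ge c_1^{2n}S(\kappa^{j-n})$, and Lemma \ref{key} applies in $\Omega_{\kappa^{j-n}}$ after rescaling. Together with \eqref{forw} it gives
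\[
S(\kappa^k)\le c_1^{2(k-j)}S(\kappa^j)\le Cc_1^{2(k-j)}w(P_{\kappa^j})\le Cw(P_{\kappa^k}).
\]
If $j<n$, then
\[
S(\kappa^k)\le c_1^{2(k-n)}Hw(P_1)\le c_1^{k-2n}Hw(P_{\kappa^k}).
\]
Using \eqref{forw} once more for the intermediate radii, we conclude that
\begin{equation}\label{back2}
S(\varrho)\le C(1+H\varrho^\gamma)\,w(P_\varrho),\qquad 0<\varrho\le\kappa.
\end{equation}
This implies \eqref{back} for every $\alpha\le\gamma$.

\medskip\noindent{\bf Step 2.} We prove \eqref{hold}. Let $C_1\ge1/\kappa$ be admissible in Theorem \ref{t1}, so that $|u/w|\le C_1\sup|u|/w(P_1)$ in $\Omega_{1/C_1}$. For $\varrho\le\varrho_0:=H^{-1/\gamma}/C_1$, estimate \eqref{back2} gives $S(\varrho)\le Cw(P_\varrho)$.

Let $m_-$ and $m_+$ be the infimum and the supremum of $u/w$ in $\Omega_\varrho$. The solutions $u-m_-w$ and $m_+w-u$ are non-negative there. One of them, say $\widetilde w$, satisfies $\widetilde w(P_\varrho)\ge\frac12(m_+-m_-)w(P_\varrho)$. Theorem \ref{t1}, applied to the pair $(w,\widetilde w)$ in $\Omega_\varrho$, gives $\widetilde w\ge c(m_+-m_-)w$ in $\Omega_{\varrho/C_1}$. Hence
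\[
\osc_{\Omega_{\varrho/C_1}}\frac uw\le(1-c)\osc_{\Omega_\varrho}\frac uw,\qquad \varrho\le\varrho_0.
\]
By iteration there is a constant $\alpha\in(0,\gamma]$ such that
\[
\osc_{\Omega_\varrho}\frac uw\le C\Big(\frac\varrho{\varrho_0}\Big)^\alpha\frac{\sup|u|}{w(P_1)},\qquad \varrho\le1/C_1.
\]
Since $H\ge1$, we have $\varrho_0^{-\alpha}\le CH$, and \eqref{hold} follows.
\end{proof}

A Liouville theorem follows at once.

\begin{corollary}
Assume {\rm(W)} and $b=0$. Any two non-negative solutions $u_1,u_2$ in $\Omega$ which vanish on $\Gamma$ and grow at most polynomially are linearly dependent.
\end{corollary}

\begin{proof}
Let $w=u_1+u_2\not\equiv0$, and take $q$ with $S(R)=o(R^q)$ as $R\to\infty$. With $\sigma$ as in Lemma \ref{key}, the inequality $S(\sigma R)\ge\sigma^qS(R)$ must hold for arbitrarily large $R$. So $S(R_k)\le Cw(P_{R_k})$ along a sequence $R_k\to\infty$. We apply \eqref{hold} to $u_1/w$ with $r=R_k$ and let $k\to\infty$.
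\end{proof}

\section{A counterexample}\label{s5}

In the domain of Theorem \ref{t3}, trajectories can pass from $\{x_d<0\}$ to $\{x_d>0\}$ but cannot return. The origin can be approached from both sides, and each side has its own rate of vanishing. We build the example from self-similar solutions of the kind used in \cite{HJV}.

\begin{proof}[Proof of Theorem \ref{t3}]
All functions will depend only on $(x_d,v_d)$, so we take $d=1$.

\medskip\noindent{\bf Step 1.} We check \eqref{lip} for $\psi=-\mu x_+^{1/3}$, with any $\mu>0$. For two points $z_0,z_1$ of the graph, put $p_i=(x_i)_+^{1/3}$, $\eta=|p_1-p_0|$ and $R=\|z_0^{-1}\circ z_1\|'$. Then
\[
\eta^2\max\{p_0,\eta\}\le|p_1^3-p_0^3|\le|x_1-x_0|\le R^3+\mu p_0R^2.
\]
If $\eta>R$, this gives $\eta^2\le(1+\mu)R^2$. So \eqref{lip} holds with $M=\max\{1,\mu\sqrt{1+\mu}\}$.

\medskip\noindent{\bf Step 2.} For $x>0$, the function $x^{\lambda/3}\Phi(vx^{-1/3})$ solves $v\partial_xu=\partial_{vv}u$ exactly when
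\begin{equation}\label{ode}
\Phi''+\tfrac13\xi^2\Phi'-\tfrac\lambda3\xi\Phi=0.
\end{equation}
In the variable $s=-\xi^3/9$ this is Kummer's equation with parameters $(-\frac\lambda3,\frac23)$. We choose the solution
\[
\Phi_\lambda(\xi)=\frac{\mathsf\Gamma(\frac13)}{\mathsf\Gamma(1+\frac\lambda3)}\,{}_1F_1\Big(-\frac\lambda3;\frac23;s\Big)
+\frac{\mathsf\Gamma(-\frac13)}{\mathsf\Gamma(\frac{2+\lambda}3)}\,\frac{\xi}{9^{1/3}}\,{}_1F_1\Big(\frac{1-\lambda}3;\frac43;s\Big),
\]
where $\mathsf\Gamma$ is Euler's function. It is entire in $(\lambda,\xi)$. We use two standard facts from \cite[Chapter 13]{NIST}.

First, by the connection formula and Kummer's transformation,
\[
\Phi_\lambda(\xi)=e^{-\xi^3/9}\,U\big(\tfrac{2+\lambda}3,\tfrac23,\tfrac{\xi^3}9\big),\qquad \xi>0,
\]
where $U$ is Tricomi's function. Hence, for $\lambda\ge0$, $\Phi_\lambda$ is positive on $[0,\infty)$ and decays exponentially at $+\infty$ together with its derivatives.

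Second, ${}_1F_1(p;q;s)\sim\mathsf\Gamma(q)e^ss^{p-q}/\mathsf\Gamma(p)$ as $s\to+\infty$, provided that $p,q\notin\{0,-1,\dots\}$. With the reflection formula this gives, for $\frac12<\lambda<1$,
\[
\lim_{\xi\to-\infty}e^{-s}s^{\frac{\lambda+2}3}\Phi_\lambda(\xi)=\frac2{\sqrt3}\Big(\sin\frac{\pi(1-\lambda)}3-\sin\frac{\pi\lambda}3\Big)<0.
\]
For these $\lambda$, therefore, $\Phi_\lambda$ has a largest real zero $-\mu<0$. This zero is simple by \eqref{ode}.

By \eqref{ode}, $\Phi_0$ is a positive multiple of $\int_\xi^\infty e^{-\tau^3/9}d\tau$, so it has no real zeros. Consequently, for each real $\xi$, the entire function $\lambda\mapsto\Phi_\lambda(\xi)$ has at most countably many zeros. Since $\Phi_1$ also has at most countably many zeros, we can fix $\lambda\in(\frac12,1)$ such that $\Phi_1(-\mu)\ne0$.

\medskip\noindent{\bf Step 3.} Let $\Omega=\{v>-\mu x_+^{1/3}\}$. For $\nu\in\{\lambda,1\}$ put
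\[
W_\nu=x^{\nu/3}\Phi_\nu(vx^{-1/3})\quad\text{if }x>0,\qquad W_\nu=0\quad\text{if }x\le0.
\]
Since $v>0$ on $\Omega\cap\{x=0\}$, these are smooth solutions in $\Omega$. They are continuous in $\overline\Omega$. With $k=\mu/\Phi_1(-\mu)$, both $W_\lambda$ and $v+kW_1$ vanish on $\partial\Omega$.

The function $\xi+k\Phi_1(\xi)$ vanishes at $-\mu$ and is positive for large $\xi$. Since the zero of $\Phi_\lambda$ at $-\mu$ is simple, there is $N>0$ with $\xi+k\Phi_1\ge-N\Phi_\lambda$ on $[-\mu,\infty)$. Hence $v+kW_1\ge-NW_\lambda$ in $\Omega_1$. Define
\[
w=v+kW_1+(N+1)W_\lambda,\qquad u=w+W_\lambda.
\]
In $\Omega_1$ we have $u=w=v>0$ where $x\le0$, and $u\ge w\ge W_\lambda>0$ where $x>0$. In particular $w(P_\varrho)=\varrho/2$ and $\sup_{\Omega_\varrho}w\ge\Phi_\lambda(0)\varrho^\lambda$. Finally, $u/w=1$ for $x\le0$. On the other hand, since $\lambda<1$, we have $u/w\to(N+2)/(N+1)$ as $x\downarrow0$ along $v=0$.
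\end{proof}

\begin{remark}
Replacing $x$ by $\tau x$ gives the same example for $A=\tau I$ and $\psi=-\mu\tau^{1/3}(x_d)_+^{1/3}$. Letting $\tau\to0$ shows that $\eps_0$ in \eqref{small} must depend on $\Lambda$.
\end{remark}

\appendix
\section{Curved walls}\label{app}

We justify Remark \ref{rwall} by the usual flattening; see \cite{Si,Zh}. Let the spatial domain be $\{x_d>\varphi(x')\}$ with $\varphi\in C^{1,1}$. Put
\[
\tilde x=\Psi(x)=(x',\,x_d-\varphi(x')),\qquad \tilde v=J(x)v=(v',\,v_d-\nabla\varphi(x')\cdot v'),
\]
where $J$ is the Jacobian matrix of $\Psi$. The map $(x,v)\mapsto(\tilde x,\tilde v)$ is locally bi-Lipschitz and preserves Lebesgue measure. It sends the grazing set to $\Sigma$ and the closure of the incoming boundary to $\Gamma$. On test functions we have, almost everywhere,
\[
\nabla_v=J^{T}\nabla_{\tilde v},\qquad v\cdot\nabla_x=\tilde v\cdot\nabla_{\tilde x}-(\nabla^2\varphi\,v'\cdot v')\,\partial_{\tilde v_d}.
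\]
Lipschitz test functions are admissible in the weak formulation, and the coefficient of $\partial_{\tilde v_d}$ does not depend on $\tilde v_d$. After an integration by parts in $\tilde v_d$, we see that the transformed function solves \eqref{PDE} with
\[
\tilde A=JAJ^{T},\qquad \tilde b=Jb+(\nabla^2\varphi\,v'\cdot v')\,e_d.
\]
Near a grazing point with velocity $v_0$, these coefficients satisfy Assumption \ref{assA} with a constant that depends only on $d$, $\Lambda$, $|v_0|$ and $\|\varphi\|_{C^{1,1}}$. Theorems \ref{t1} and \ref{t2} therefore apply in the new variables.

\end{document}
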